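\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem,booktabs}
\usepackage[hidelinks]{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem*{question}{Question}
\numberwithin{equation}{section}

\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\An}{\mathbb A}
\newcommand{\id}{\operatorname{id}}
\newcommand{\pr}{\operatorname{pr}}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cC}{\mathcal C}
\newcommand{\sT}{\mathsf T}
\newcommand{\eps}{\varepsilon}

\title[Exact conditions for rigidity]
{Exact Arithmetic Conditions for Rigidity of Disk Pseudo-Rotations
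from $C^1$ to $C^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
In each of the classes $C^1$, $C^{1,\beta}$ and $C^2$, we determine the
rotation numbers for which all area-preserving disk pseudo-rotations are
$C^0$-rigid. For $0<\beta\le1$, a non-rigid $C^{1,\beta}$ example exists
if and only if some subsequence $(Q_m)$ of the continued-fraction
denominators satisfies
$\sum_m\bigl(\frac{2+2\beta}{2+\beta}\bigr)^mQ_m^{-1}\log Q_{m+1}<\infty$.
A non-rigid $C^1$ example exists if and only if the rotation number has
finite exponential type, which answers a question of Wang and Yu.
Rigidity follows from a frequency bound for points where a contracted arc
crosses an expanded one. The examples come from a strong shear that is
renewed at each stage of an approximation by conjugation.
\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

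\section{Introduction}

The iterates of an irrational rotation come arbitrarily close to the
identity. Bramham \cite{Bramham} asked whether every pseudo-rotation of
the disk shares this property, and proved it for very well approximated
rotation numbers. The answer is now known to depend on both regularity and
arithmetic. We determine this dependence exactly in the H\"older scale
from $C^1$ to $C^2$.

Our starting point is the paper of Wang--Yu \cite{WY}. They proved
rigidity of $C^{1,\beta}$ pseudo-rotations with non-Brjuno rotation
number, extending the $C^2$ theorem of Avila--Fayad--Le
Calvez--Xu--Zhang \cite{AFLXZ}. They also extended the non-rigid $C^1$
examples of Liu--Wang--Yu \cite{LWY} to all rotation numbers of zero
exponential type, and asked whether finite positive type forces rigidity
in class $C^1$ \cite[\S1.3, Question~(i)]{WY}. Since then,
Wang--Yu--Zhou \cite{WYZ} have constructed smooth mixing
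pseudo-rotations for a class of Liouville Brjuno numbers. They also
showed that the denominators of a smooth pseudo-rotation that is not
$C^\infty$-rigid satisfy
\begin{equation}\label{eq:WYZ}
 \#\{n:\log q_{n+1}\ge xq_n\}=O(\log(1/x))\qquad(x\to0).
\end{equation}
In each regularity these results leave a gap between the necessary and
the sufficient conditions.

\subsection{Conventions and arithmetic}
Let $\D$ be the closed unit disk, $\T=\R/\Z$ and
$\mathcal R_\alpha(z)=e^{2\pi i\alpha}z$. By a \emph{pseudo-rotation} we
mean a homeomorphism of $\D$ that preserves orientation and area and has
$0$ as its only periodic point. Its rotation number $\alpha$ is that of
the boundary map, and is irrational. It is \emph{$C^0$-rigid}, or simply
rigid, if $\liminf_{n\to\infty}\|F^n-\id\|_0=0$. Here $\|\cdot\|_0$ is
the supremum norm; $[\,\cdot\,]_\beta$ denotes the H\"older seminorm and
$\|\cdot\|_\T$ the distance to $\Z$. For non-integer $r$, the class $C^r$
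is $C^{\lfloor r\rfloor,r-\lfloor r\rfloor}$.

Let $p_n/q_n$ be the convergents of $\alpha$. We call the $q_n$
\emph{denominators}, and use freely that $q_{n+2}\ge2q_n$ and
$\|q_n\alpha\|_\T<1/q_{n+1}$. The \emph{exponential type} of $\alpha$ is
$\cE(\alpha)=\limsup_nq_n^{-1}\log q_{n+1}$.

\begin{definition}
For $0<\theta\le1$, the \emph{geometric Brjuno class} $\cG(\theta)$
consists of the irrationals having a sequence of denominators
$Q_0<Q_1<\cdots$, not necessarily consecutive, such that
\begin{equation}\label{eq:G}
 \sum_{m\ge0}\theta^{-m}\frac{\log Q_{m+1}}{Q_m}<\infty.
\end{equation}
For $1\le r\le\infty$ we put $\theta_r=\frac12(1+\frac1r)$.
\end{definition}

Since $\sum_{q_n\ge Q}1/q_n\le4/Q$, the class $\cG(1)$ is the Brjuno
class. Two further cases are easy to describe. If
$\log q_{n+1}\le q_n/\log q_n$ for large $n$, then $\alpha$ lies in every
$\cG(\theta)$: take for $Q_{m+1}$ the largest denominator not exceeding
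$\exp(Q_m/\log Q_m)$. If $\log q_{n+1}\ge\sqrt{q_n}$ for large $n$, then
$q_n^{-1}\log q_{n+2}\to\infty$, so only finitely many denominators can be
skipped in \eqref{eq:G}. In that case
\begin{equation}\label{eq:example}
 \alpha\in\cG(\theta)\iff
 \sum_n\theta^{-n}\frac{\log q_{n+1}}{q_n}<\infty.
\end{equation}
In particular the classes $\cG(\theta)$ increase strictly with $\theta$.

\subsection{Main results}
The first theorem replaces the non-Brjuno hypothesis of
\cite[Theorem~1]{WY} by a necessary and sufficient condition.

\begin{theorem}\label{thm:holder}
Let $0<\beta\le1$ and let $\alpha$ be irrational. All $C^{1,\beta}$
pseudo-rotations with rotation number $\alpha$ are $C^0$-rigid if and
only if
\[
 \alpha\notin\cG\Bigl(\frac{2+\beta}{2+2\beta}\Bigr).
\]
For $C^2$ pseudo-rotations the condition is $\alpha\notin\cG(3/4)$.
\end{theorem}

For example, if $\log q_{n+1}\sim(3/4)^nq_n/n$, then $\alpha$ is Brjuno
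and satisfies \eqref{eq:WYZ}, but by \eqref{eq:example} every $C^2$
pseudo-rotation with this rotation number is rigid. If the factor $1/n$ is
replaced by $1/n^2$, there is a non-rigid $C^2$ example.

At $\beta=0$ the summability condition becomes a boundedness condition.

\begin{theorem}\label{thm:C1}
Let $\alpha$ be irrational. All $C^1$ pseudo-rotations with rotation
number $\alpha$ are $C^0$-rigid if and only if $\cE(\alpha)=\infty$.
\end{theorem}

Rigidity at infinite type is \cite[Theorem~2]{AFLXZ}. The new range is
$0<\cE(\alpha)<\infty$, where the answer to the question of Wang and Yu
is negative for every $\alpha$. One construction gives the examples for
both theorems, and it works in all regularities.

\begin{theorem}\label{thm:examples}
Let $1\le r\le\infty$ and let $\alpha$ be irrational. Assume
$\cE(\alpha)<\infty$ if $r=1$, and $\alpha\in\cG(\theta_r)$ if $r>1$.
There is a $C^r$ pseudo-rotation $F$ such that:
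\begin{enumerate}[label=\textnormal{(\roman*)}]
\item $F=\mathcal R_\alpha$ near $0$ and near $\partial\D$;
\item $F$ is a $C^r$ limit of smooth area-preserving conjugates of
$\mathcal R_\alpha$;
\item some point $o$ satisfies $\inf_{n\ne0}|F^n(o)-o|>0$. In particular
$F$ is not $C^0$-rigid.
\end{enumerate}
\end{theorem}

The examples of \cite{LWY,WY} rest on a Denjoy map of a smooth invariant
circle. At positive type this is impossible for a $C^1$ map
\cite[Theorem~4 and Remark~9.6]{WY}, and our construction uses no such
circle. The maps it produces are not small perturbations of
$\mathcal R_\alpha$. Table~\ref{tab} collects the results.

\begin{table}[htbp]
\caption{Existence of a non-rigid pseudo-rotation.}\label{tab}
\centering\small
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{@{}lll@{}}
\toprule
Regularity & Sufficient condition & Necessary condition\\
\midrule
$C^1$ & $\cE(\alpha)<\infty$ & the same \cite{AFLXZ}\\
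$C^{1,\beta}$, $0<\beta\le1$ & $\alpha\in\cG(\theta_{1+\beta})$ & the same\\
$C^2$ & $\alpha\in\cG(3/4)$ & the same\\
$C^r$, $2<r\le\infty$ & $\alpha\in\cG(\theta_r)$ & $\alpha\in\cG(3/4)$\\
\bottomrule
\end{tabular}
\end{table}

\subsection{A remaining rigidity question}
Above $C^2$ our two conditions differ, and we do not obtain a criterion.

\begin{question}
Let $2<r\le\infty$ and $\alpha\in\cG(3/4)\setminus\cG(\theta_r)$. Does
there exist a non-rigid $C^r$ pseudo-rotation with rotation number
$\alpha$?
\end{question}

\subsection{Proofs and organization}
As in \cite{AFLXZ,WY}, non-rigidity forces $\|DF^{q_n}\|_0$ to be at least
a power of $q_{n+1}$, so the task is to bound derivative growth. Those
papers use a finite version of Katok's closing lemma. We use Franks' lemma
\cite{Franks} to show that an orbit rarely visits a point where a
contracted arc crosses an expanded one. It follows that the growth rate
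drops by the factor $\theta_r$ from one arithmetic scale to the next. An
additional loss at each scale produces the terms of \eqref{eq:G}. The
times at which we find the arcs are Pliss times \cite{Pliss}, close in
spirit to Burguet's geometric times \cite{Burguet}. Related lower bounds
on the size of stable and unstable manifolds appear in \cite{CP,BLY}.

The examples are built by approximation by conjugation \cite{AK} with a
fixed rotation. As in \cite{LWY,WY,WYZ}, a conjugacy changes by one small
factor from each level of a tower to the next. The new point is that each
conjugacy contains a very strong shear of very small amplitude. Small
kicks on both sides of this shear compose to a hyperbolic map; compare
Young's cocycles \cite{Young}. Conjugating a thin shear by that map gives
the shear for the next stage, and the growth rate is multiplied by
$\theta_r$ up to a summable error. The exponent $1/r$ enters as in
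Misiurewicz's example \cite{Mis}.

Part~\ref{part:rigidity} proves the rigidity assertion of
Theorem~\ref{thm:holder}. Part~\ref{part:examples} proves
Theorem~\ref{thm:examples} and deduces the other two theorems. The parts
share only Lemma~\ref{lem:sign}, and their notation is independent.

\part{Rigidity in the H\"older classes}\label{part:rigidity}

\section{Free disks and rotational deviations}

In this part $0<\beta\le1$, $r=1+\beta$, $\theta=\theta_r$, and $F$ is a
$C^{1,\beta}$ pseudo-rotation with rotation number $\alpha$ which is
\emph{not} rigid. We prove that $\alpha\in\cG(\theta)$. The positive
constants $C,c$ depend only on $F$ and $\beta$, and may change from line
to line. We often use that a $2\times2$ matrix of determinant one has the
same norm as its inverse.

Let $\An=\operatorname{int}\D\setminus\{0\}$. Polar coordinates identify
its universal cover with $\R\times(0,1)$, with deck translation $\sT$ and
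angular coordinate $\pr_1$. A set is \emph{free} for a map if it is
disjoint from its image. We quote three facts.
\begin{enumerate}[label=(F\arabic*)]
\item The matrix $DF(0)$ is conjugate to a rotation, and $F|_\An$ has a
lift $\widetilde F$ all of whose orbits have rotation number $\alpha$
\cite{Franks}, \cite[\S1.1]{AFLXZ}.
\item For $t\ge1$,
$\|F^t-\id\|_0\le C(1+\|DF^t\|_0)\|t\alpha\|_\T^{1/2}$
\cite[Corollary~B]{AFLXZ}, \cite[Lemma~5.3]{WY}.
\item Let $g$ be an orientation-preserving plane homeomorphism and
$U_0,\dots,U_p=U_0$, $p\ge1$, free open topological disks, any two of them
disjoint or equal. If each $U_i$, $i<p$, has a positive iterate meeting
$U_{i+1}$, then $g$ has a fixed point \cite[Proposition~1.3]{Franks}.
\end{enumerate}

\subsection{Free disks at expanding points}
Put $\Lambda(t)=\max_{0\le j\le t}\log\|DF^j\|_0$. Since $F$ is not rigid,
(F2) gives
\begin{equation}\label{eq:nonrigid}
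 \log q_{n+1}\le2\Lambda(q_n)+C\le Cq_n.
\end{equation}
This is the only use of non-rigidity. For large $n$ set
\[
 \Lambda_n=\Lambda(q_n)+\log q_{n+1}+\frac{q_n}{\log\log q_n}.
\]
Telescoping the chain rule gives $[DF^{\pm t}]_\beta\le Cte^{3\Lambda(t)}$.
Hence, for fixed $k$ and large $n$,
\begin{equation}\label{eq:holder}
 \|DF^t\|_0\le e^{k\Lambda_n},\qquad [DF^t]_\beta\le e^{4k\Lambda_n}
 \qquad(|t|\le kq_n).
\end{equation}

\begin{lemma}\label{lem:free}
For each integer $k\ge1$ there is an integer $C_k\ge1$ such that the
following holds for large $n$. If $G=F^{\pm q_n}$ and
$\|DG^k(z)\|\ge e^{2\Lambda_n}$, then the open disk
$B(z,e^{-C_k\Lambda_n})$ lies in $\An$ and is free for $G$.
\end{lemma}

\begin{proof}
\textit{1. The center and the boundary.}
We claim that $\|DG^k\|\le e^{\Lambda_n}$ on $\partial\D\cup\{0\}$. At $0$
this follows from (F1). Let $f=F|_{\partial\D}$. The function $\log f'$
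has mean zero for the invariant probability measure. As in the proof of
the Denjoy--Koksma inequality \cite{Herman}, any $q_j$ consecutive points
of an orbit lie one in each of $q_j$ arcs $J_i$ that tile the circle and
have equal invariant measure. Therefore
\[
 |\log(f^{q_j})'|\le C\sum_i|J_i|^\beta\le Cq_j^{1-\beta}.
\]
Take $q_j\le\sqrt{q_n}<q_{j+1}$, so that $q_j\ge c\log q_n$ by
\eqref{eq:nonrigid}. Division of $t$ by $q_j$ gives
$|\log(f^t)'|\le M:=Ckq_n(\log q_n)^{-\beta}$ for $|t|\le kq_n$. In
tangent--normal frames $DF$ is triangular with diagonal $(f',1/f')$.
Multiplying these matrices, we get $\|DG^k\|\le Ckq_ne^{2M}\le e^{\Lambda_n}$
on $\partial\D$. By \eqref{eq:holder}, the claim shows that $z$ is at
distance at least $e^{-4k\Lambda_n/\beta}$ from $\partial\D\cup\{0\}$.

\textit{2. Freeness.}
Let $d=e^{-C_k\Lambda_n}$ with $C_k$ large, and suppose that $B(z,d)$ is
not free. Then $|G(z)-z|\le2de^{\Lambda_n}$, and
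$|G^j(z)-z|\le2kde^{k\Lambda_n}$ for $0\le j\le k$. With $A=DG(z)$,
\eqref{eq:holder} gives $\|DG^k(z)-A^k\|\le1$. If
$|\operatorname{tr}A|\le3$, the Cayley--Hamilton identity gives
$\|A^k\|\le4^ke^{\Lambda_n}$, against the hypothesis. So
$|\det(A-I)|=|2-\operatorname{tr}A|\ge1$ and
$\|(A-I)^{-1}\|\le2e^{\Lambda_n}$. For $|y-z|\le R:=8de^{2\Lambda_n}$,
\[
 |y-(A-I)^{-1}(G(y)-y)-z|
 \le2e^{\Lambda_n}\bigl(2de^{\Lambda_n}+e^{4\Lambda_n}R^{1+\beta}\bigr)\le R.
\]
By Brouwer's theorem $G$ has a fixed point within distance $R$ of $z$. By
step~1 it is not $0$, a contradiction.
\end{proof}

\subsection{Disk chains}
The next lemma says that free disks can return in only one direction.

\begin{lemma}\label{lem:sign}
Let $g$ lift an area-preserving homeomorphism of $\An$ isotopic to the
identity, and suppose that all orbits of $g$ have rotation number
$\varrho\ne0$. Let $U_1,U_2$ be bounded open disks, free for $g$, any two
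of whose deck translates are disjoint or equal. If
\[
 g^{m_1}(U_1)\cap U_2\ne\varnothing,\qquad
 g^{m_2}(U_2)\cap\sT^lU_1\ne\varnothing\qquad(m_1,m_2\ge1),
\]
then $l\varrho>0$. The same conclusion holds if
$g^m(U_1)\cap\sT^lU_1\ne\varnothing$ with $m\ge1$.
\end{lemma}

\begin{proof}
By Poincar\'e recurrence some orbit starting in $U_1$ meets the translates
of $U_1$ infinitely often. Thus $g^{m'}(U_1)\cap\sT^{l'}U_1\ne\varnothing$
for some $m'\ge1$ and some $l'$ with $l'\varrho>0$. If $l\varrho\le0$, then
$|l'|$ translates of the given chain, followed by $|l|$ translates of this
return, form a closed chain. By (F3), $g$ has a fixed point, which is
impossible since $\varrho\ne0$. For the last assertion take $U_2=\sT^lU_1$.
\end{proof}

Put $\widetilde G_n=\sT^{-p_n}\widetilde F^{q_n}$, and let $\sigma_n$ be the
sign of $q_n\alpha-p_n$.

\begin{lemma}\label{lem:deviation}
For large $n$, all $z$ in the cover and all $m\ge0$,
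\[
 \sigma_n\bigl(\pr_1\widetilde G_n^m(z)-\pr_1z\bigr)
 \le\frac{2m}{q_{n+1}}+e^{Cq_{n+1}}.
\]
\end{lemma}

\begin{proof}
We treat $\sigma_n=1$; the other case is symmetric. Write $p/q$ for
$p_{n+1}/q_{n+1}$ and let $g=\widetilde G_{n+1}$, which has negative
rotation number. Its displacement $\pr_1g-\pr_1$ is bounded by $Cq$. For a
unit vector $e$ and $0<\rho<1$, the point $F^q(\rho e)$ has the direction of
$\int_0^1DF^q(t\rho e)e\,dt$. This vector has length at least $e^{-Cq}$,
and is $\beta$-H\"older in $(e,\rho)$ with constant $e^{Cq}$. So $\An$ is
covered by at most $e^{Cq}$ open polar rectangles for which the angular
width and the oscillation of the displacement are less than $1/(2q)$.

Call a rectangle fast if it contains a point of displacement at least
$1/q$. Its lifts are then free for $g$. By Lemma~\ref{lem:sign}, the total
displacement between two visits to a fast rectangle is negative. Follow an
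orbit segment of length $j$. On meeting a fast rectangle, skip to the last
visit to it and then take one step. Each fast rectangle is used at most
once, and every other step has displacement less than $1/q$. Hence
$\pr_1g^j-\pr_1\le j/q+e^{Cq}$, and so
\[
 \pr_1\widetilde F^t-\pr_1\le tp/q+t/q^2+e^{Cq}\qquad(t\ge0).
\]
Take $t=mq_n$ and use $pq_n-p_nq=1$.
\end{proof}

\section{Crossing points are rare}

Fix the constants
\[
 c_0=\theta^{12}/6,\qquad k=\lceil16/c_0\rceil,\qquad K=(C_k+1)k^2,
\]
and, for large $n$, put
\[
 \ell_n=\frac\beta{40}\log q_{n+1},\qquad H_n=Kq_n,\qquad
 \rho_n=e^{-5\ell_n/\beta},\qquad \delta_n=e^{-C_k\Lambda_n}.
\]

\begin{definition}
A point $x\in\D$ belongs to the set $X_n$ of \emph{crossing points} if
there are unit vectors $e^+,e^-$ with $|\det(e^+,e^-)|\ge e^{-\ell_n}$ and
the following property. For each sign, the points $x_i=F^{\pm i}(x)$ and
the numbers $d_i=|DF^{\pm i}(x)e^\pm|$ satisfy, for $0\le j\le i\le H_n$,
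\begin{align}
 \|DF^{\pm(i-j)}(x_j)\|\,d_i^{\,r}&\le\exp(\ell_n-ie^{-\ell_n})\,d_j,
 \label{eq:C1}\\
 \log d_i&\le\ell_n-\frac{c_0\Lambda_n}{4q_n}\,i.\label{eq:C2}
\end{align}
\end{definition}

Through such a point pass two transverse arcs, which shrink into free
disks in the two time directions.

\begin{lemma}\label{lem:arcs}
Let $n$ be large, $G=F^{q_n}$ and $x\in X_n$. Then $|x|\ge10\rho_n$. For
each sign there are an integer $1\le m^\pm\le K$ and a $C^1$ arc
$\gamma^\pm:[-\rho_n,\rho_n]\to\An$ such that, with
$z^\pm=G^{\pm m^\pm}(x)$,
\[
 \gamma^\pm(0)=x,\qquad|(\gamma^\pm)'-e^\pm|\le e^{-2\ell_n},\qquad
 G^{\pm m^\pm}(\gamma^\pm)\subset B(z^\pm,\delta_n/3).
\]
The disks $B(z^\pm,\delta_n)$ lie in $\An$ and are free for $G$.
\end{lemma}

\begin{proof}
We treat the plus sign. Suppose that $|x|<10\rho_n$. In a norm preserved
by $DF(0)$ we have $\|DF(z)\|\le1+C|z|^\beta$. Since
$\rho_n^\beta=e^{-5\ell_n}$, it follows that $\|DF^i(x)\|\le C$ and
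$d_i\ge c$ for $i\le e^{4\ell_n}$. If $H_n\le e^{4\ell_n}$, this
contradicts \eqref{eq:C2} at $i=H_n$. Otherwise it contradicts
\eqref{eq:C1} at $j=0$ and $i=\lfloor e^{4\ell_n}\rfloor$.

Next put $D_j=\log d_{jkq_n}$ and $j_0=C_k+1$. By \eqref{eq:holder} and
\eqref{eq:C2},
\[
 -jk\Lambda_n\le D_j\le(1-4j)\Lambda_n\qquad(0\le j\le j_0k).
\]
Some $j\in[j_0,j_0k)$ has $D_{j+1}<D_j-2\Lambda_n$, since otherwise
$D_{j_0k}\ge-3j_0k\Lambda_n$. Set $m^+=jk$ and $J=m^+q_n$. Then
$\|DG^k(x_J)\|\ge e^{2\Lambda_n}$, so Lemma~\ref{lem:free} applies at
$z^+=x_J$. Moreover $d_J<\delta_n/3$.

Let $v_i=DF^i(x)e^+$ and $\gamma_i(t)=F^{i-J}(x_J+tv_J)$ for
$|t|\le\rho_n$. These arcs lie in $\An$ because $\gamma_J$ does. We show by
downward induction that $|\gamma_j'-v_j|\le e^{-2\ell_n}d_j$. If this holds
for all $i\in(j,J]$, then $|\gamma_i'|\le2d_i$ and
$|\gamma_i-x_i|\le2\rho_nd_i$ for these $i$. Hence
$\gamma_{i-1}'=DF^{-1}(x_i)(\gamma_i'+\xi_i)$ with
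$|\xi_i|\le C\rho_n^\beta d_i^{\,r}$. Summing and using \eqref{eq:C1},
\[
 |\gamma_j'-v_j|\le C\rho_n^\beta\sum_{j<i\le J}\|DF^{i-j}(x_j)\|\,d_i^{\,r}
 \le C\rho_n^\beta e^{2\ell_n}d_j\le e^{-2\ell_n}d_j.
\]
Take $\gamma^+=\gamma_0$.
\end{proof}

For a function $E$ on $\D$ write $\Sigma_TE=\sum_{0\le t<T}E\circ F^t$, and
let $\varpi_n=\ell_n\mathbf 1_{X_n}$.

\begin{proposition}\label{prop:rare}
For large $n$ and all $T\ge0$, we have
$\Sigma_T\varpi_n\le q_{n+1}^{-1/2}T+e^{Cq_{n+1}}$ on $\D$.
\end{proposition}

\begin{proof}
Choose the data of Lemma~\ref{lem:arcs} at each point of $X_n$. Divide
$X_n$ into classes within which the points vary by at most
$\rho_ne^{-2\ell_n}$ and the vectors $e^\pm$ by at most $e^{-2\ell_n}$. This
can be done with at most
$C\rho_n^{-2}e^{8\ell_n}\le Cq_{n+1}^{9/20}$ classes. All arcs of one class
lie in a round disk of radius $3\rho_n$ that misses $0$. We lift them by a
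single branch of the angle on that disk.

If $x,y$ are in one class, then
\[
 |\gamma_x^+(t)-\gamma_y^-(t')-(te_x^+-t'e_x^-)|\le4\rho_ne^{-2\ell_n}.
\]
Since $|\det(e_x^+,e_x^-)|\ge e^{-\ell_n}$, Brouwer's theorem shows that
$\gamma_x^+$ meets $\gamma_y^-$. So do their lifts.

Suppose also that $y=G^m(x)$ with $G=F^{q_n}$ and $m>2K$, and write
$\widetilde G_n^m(\tilde x)=\sT^l\tilde y$. Put $a=m_y^-$ and $a'=m_x^+$.
Let $U_1$ and $U_2$ be the lifts of $B(z_y^-,\delta_n/3)$ and
$B(z_x^+,\delta_n/3)$ that contain
$\widetilde G_n^{-a}(\tilde\gamma_y^-)$ and
$\widetilde G_n^{a'}(\tilde\gamma_x^+)$. Then
\[
 \widetilde G_n^{a+a'}(U_1)\cap U_2\ne\varnothing,\qquad
 \widetilde G_n^{m-a-a'}(U_2)\cap\sT^lU_1\ne\varnothing.
\]
If the two disks meet in $\An$, enlarge both $U_1$ and $U_2$ to lifts of the
free disk $B(z_x^+,\delta_n)$. In either case Lemma~\ref{lem:sign} gives
$\sigma_nl\ge1$.

Now let a $G$-orbit segment of length $m$ visit one class $V$ times.
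Keeping every $(2K+1)$st visit, we find a subsegment that turns at least
$V/(2K+1)-2$ times in the direction $\sigma_n$. By
Lemma~\ref{lem:deviation}, $V\le Cm/q_{n+1}+e^{Cq_{n+1}}$. An $F$-orbit
segment of length $T$ splits into $q_n$ segments of $G$-orbits, of length
at most $T/q_n+1$. It therefore visits $X_n$ at most
$Cq_{n+1}^{-11/20}T+e^{Cq_{n+1}}$ times. Multiply by $\ell_n$.
\end{proof}

\section{The loss of growth between two scales}

Put $\kappa=\beta^2/560$, so that $\kappa\log q_{n+1}=\beta\ell_n/14$.

\begin{definition}
Let $v,b>0$ and $E:\D\to[0,\infty)$. The triple $(v,b,E)$ is a \emph{growth
bound} if
\[
 \log\|DF^T(x)\|\le vT+b+\Sigma_TE(x)\qquad(x\in\D,\ T\ge0).
\]
It is \emph{adapted to $n$} if $v\ge c_0\Lambda_n/(2q_n)$,
$b\le\kappa\log q_{n+1}$ and $E\ge\varpi_n$.
\end{definition}

A bound adapted to $n$ improves by the factor $\theta$ beyond time $2H_n$.
We need a version in which a second bound controls the two ends of the
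orbit segment.

\begin{proposition}\label{prop:loss}
Let $(v,b,E)$ and $(v',b',E)$ be growth bounds adapted to $m$ and $n$,
respectively, with $v'\le v$, $b\le b'$ and $b$ sufficiently large. Then,
for all $x$ and $T\ge0$,
\[
 \log\|DF^T(x)\|\le(\theta v'+e^{-b})T+\theta(v-v')\min\{T,2H_n\}
 +6b'+Cq_m+\Sigma_TE(x).
\]
\end{proposition}

\begin{proof}
\textit{1. Cores and records.}
Write $x_t=F^t(x)$ and $\chi=e^{-b}$. If $T>2H_n$, call $[0,H_n]$ and
$[T-H_n,T]$ the ends and $[H_n,T-H_n]$ the middle. Otherwise $[0,T]$ is a
single end. Define $\phi(0)=0$ and
\[
 \phi(t+1)-\phi(t)=\chi+E(x_t)+
 \begin{cases}v&\text{if $[t,t+1]$ lies in an end},\\
 v'&\text{otherwise}.\end{cases}
\]
There are at most three \emph{cores}. One is the middle, with data
$(\nu,\bar v,B)=(n,v',b')$. The others are the ends with $H_m$ steps
removed on both sides, with data $(\nu,\bar v,B)=(m,v,b)$. At most $4H_m$
steps lie outside the cores. The $H_\nu$-neighborhood of a core is
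contained in $[0,T]$, and for $i\le j$ in this neighborhood
\begin{equation}\label{eq:core}
 \begin{gathered}
 \log\|DF^{j-i}(x_i)\|\le\phi(j)-\phi(i)-\chi(j-i)+B,\\
 \phi(j)-\phi(i)\ge\bar v(j-i).
 \end{gathered}
\end{equation}

Let $\mathbf u,\mathbf s$ be unit vectors most expanded and most contracted
by $DF^T(x)$. Put $u_t=\log|DF^t(x)\mathbf u|$,
$s_t=\log|DF^t(x)\mathbf s|$, and
\begin{align*}
 U(t)&=ru_t-\phi(t),& \overline U(t)&=\max_{0\le i\le t}U(i),\\
 S(t)&=-rs_t-\phi(t),& \underline S(t)&=\min_{t\le i\le T}S(i).
\end{align*}
The function $W=\overline U+\underline S$ is nondecreasing, and
\begin{equation}\label{eq:W}
 2r\log\|DF^T(x)\|-2\phi(T)=U(T)+S(T)\le W(T)-W(0).
\end{equation}
Call $t$ a $U$-record if $U(t)=\overline U(t)$, and an $S$-record if
$S(t)=\underline S(t)$. The function $\overline U$ increases only on steps
that end at a $U$-record, and $\underline S$ only on steps that start at an
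$S$-record. Each increases by at most $2\Lambda(1)$ in one step. By
\eqref{eq:core}, over a subinterval $[i,j]$ of a core each of
$U,S,\overline U,\underline S$ increases by at most
\begin{equation}\label{eq:increment}
 \beta(\phi(j)-\phi(i))+2B.
\end{equation}

\textit{2. Switches.}
A \emph{switch} is a subinterval $[t,t']$ of a core, with $t<t'$, such that
$t$ is an $S$-record, $t'$ is a $U$-record, and no record lies strictly
between them. Switches have disjoint interiors, and $W$ increases by at
most $4\Lambda(1)\le B$ on each. Let $[i,j]$ be one of the complementary
intervals in the core. There no $S$-record strictly precedes a $U$-record.
So there is $t\in[i,j]$ such that $\underline S$ is constant on $[i,t]$ and
$\overline U$ is constant on $[t,j]$. By \eqref{eq:increment},
$W(j)-W(i)\le\beta(\phi(j)-\phi(i))+4B$.

Call a switch \emph{short} if $\beta(\phi(t')-\phi(t))\le5B$. Adding the
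estimates, we find that the increments over the whole core satisfy
\begin{equation}\label{eq:switches}
 \Delta W\le\beta\,\Delta\phi+4B+5B\cdot\#\{\text{short switches}\}.
\end{equation}

\textit{3. A short switch starts at a crossing point.}
Let $[t,t']$ be short. Let $e^+$ and $e^-$ be the unit vectors along
$DF^t(x)\mathbf s$ and $DF^t(x)\mathbf u$. For $0\le i\le H_\nu$ we have
$S(t+i)\ge S(t)$, and $U(t-i)\le U(t')\le U(t)+7B$ by
\eqref{eq:increment}. For either sign, put
$d_i=|DF^{\pm i}(x_t)e^\pm|$ and $\phi_i=|\phi(t\pm i)-\phi(t)|$. Then
\[
 r\log d_i\le7B-\phi_i.
\]
Since $\phi_i\ge\bar vi$, $r\le2$ and $14B\le\beta\ell_\nu$, this gives
\eqref{eq:C2} for the index $\nu$. For $j\le i$, \eqref{eq:core} gives
\[
 \log\|DF^{\pm(i-j)}(x_{t\pm j})\|\le\phi_i-\phi_j-\chi(i-j)+B,\qquad
 -\log d_j\le\phi_j-\chi j+B.
\]
The three right sides add up to $9B-\chi i$. As $\chi\ge e^{-\ell_\nu}$, this
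proves \eqref{eq:C1}.

For the angle, let $A=DF^{t'-t}(x_t)$, so that $\log\|A\|\le6B/\beta$. From
$U(t')\ge U(t)$ and $S(t')\ge S(t)$ we obtain
\[
 \log|Ae^-|-\log|Ae^+|\ge\tfrac2r(\phi(t')-\phi(t))\ge\chi\ge e^{-B}.
\]
The function $\log|Ae|$ is $\|A\|^2$-Lipschitz in the angle of $e$. Hence
the lines spanned by $e^\pm$ make an angle of at least $e^{-13B/\beta}$, and
$|\det(e^+,e^-)|\ge e^{-\ell_\nu}$. Thus $x_t\in X_\nu$, and consequently
$5B\le\beta\ell_\nu\le\beta E(x_t)$.

\textit{4. Conclusion.}
Add \eqref{eq:switches} over the cores and include the remaining steps:
\[
 W(T)-W(0)\le\beta\phi(T)+12b'+\beta\Sigma_TE(x)+CH_m.
\]
Since $(2+\beta)/(2r)=\theta$ and $\beta/(2r)=1-\theta$, \eqref{eq:W} yields
\[
 \log\|DF^T(x)\|\le\theta\phi(T)+6b'+Cq_m+(1-\theta)\Sigma_TE(x).
\]
Finally, $\phi(T)=(v'+\chi)T+(v-v')\min\{T,2H_n\}+\Sigma_TE(x)$.
\end{proof}

\section{Derivative growth and the arithmetic condition}

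\subsection{A recursion for the growth rate}
Write $\log^{[j]}$ for the $j$-fold iterated logarithm. For large real $b$
put
\[
 E_b=\sum_{\substack{q_j\le b^2\\ q_{j+1}\ge\log^{[2]}b}}\varpi_j,\qquad
 \mu(b)=\sup_{q_j\ge\log b}\frac{\Lambda_j}{q_j},\qquad
 \xi(b)=\frac1{\log^{[7]}b}.
\]
Let $v(b)$ be the least $v\ge c_0\mu(b)$ for which $(v,b,E_b)$ is a growth
bound. By \eqref{eq:nonrigid} the function $v$ is bounded.

\begin{lemma}\label{lem:recursion}
Let $b$ be large. Define $n$ by $q_n\le b^2<q_{n+1}$, and put
\[
 b^-=\tfrac12\kappa\log b,\qquad b^+=\kappa\log q_{n+1},\qquad
 a=\log^{[4]}b.
\]
At least one of the following holds:
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item $v(b)\le\theta v(b^-)-cb/q_n+\xi(b)$;
\item $b^+\le b/100$ and $v(b)\le\theta v(b^+)+\xi(b)$;
\item $v(b)\le3c_0v(a)+\xi(b)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:rare} and \eqref{eq:nonrigid},
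\[
 \Sigma_TE_a\le C(\log^{[2]}a)^{-1/2}T+\exp\exp(Ca^2).
\]
If $q_j\ge\log b=\exp\exp\exp a$, it follows that
$\Lambda(q_j)/q_j\le v(a)+C(\log^{[6]}b)^{-1/2}$. Using \eqref{eq:nonrigid}
again, we get $\mu(b)\le3v(a)+\xi(b)$. So (c) holds if $v(b)=c_0\mu(b)$.
From now on assume $v(b)>c_0\mu(b)$. Then $v(b)$ is the least slope of any
growth bound of the form $(\,\cdot\,,b,E_b)$.

Let $E$ be the sum of the $\varpi_j$ with $q_j\le b^2$ and $q_{j+1}\ge a$. By
Proposition~\ref{prop:rare},
\begin{equation}\label{eq:absorb}
 \Sigma_TE\le\Sigma_TE_b+Ca^{-1/2}T+(\log b)^C.
\end{equation}
Define $m$ by $q_m\le\sqrt b<q_{m+1}$, and put $v=v(b^-)$. By
\eqref{eq:nonrigid}, $q_m\ge\log b^-$ and $q_n\ge\log b^+$. Hence
$(v,b^-,E)$ is a growth bound adapted to $m$, and both $v$ and $v(b^+)$ are
at least $c_0\Lambda_n/q_n$. Set
\[
 (v',b')=\begin{cases}
 (\min\{v,v(b^+)\},\ b^+)&\text{if }b^+\le b/100,\\
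 (\min\{v,\theta v+e^{-b^-}\},\ b^{2/3})&\text{if }b^+>b/100.
 \end{cases}
\]
Then $(v',b',E)$ is a growth bound. In the first case this is because
$E\ge E_{b^+}$. In the second it follows from Proposition~\ref{prop:loss},
applied with both bounds equal to $(v,b^-,E)$. In both cases it is adapted
to $n$, since $\theta\ge1/2$.

Apply Proposition~\ref{prop:loss} to $(v,b^-,E)$ and $(v',b',E)$. With
\eqref{eq:absorb} this gives
\[
 \log\|DF^T\|\le\bigl(\theta v'+\tfrac12\xi(b)\bigr)T
 +\theta(v-v')\min\{T,2H_n\}+\tfrac12b+\Sigma_TE_b.
\]
For $D\ge0$ we have
$D\min\{T,2H_n\}\le b/2+T\max\{0,D-b/(4H_n)\}$. Therefore
\[
 v(b)\le\max\Bigl\{\theta v',\ \theta v-\frac b{4Kq_n}\Bigr\}+\tfrac12\xi(b).
\]
If $b^+\le b/100$, this gives (a) or (b). Otherwise
$b\le100\Lambda_n\le100vq_n/c_0$. Then
$\theta v'\le\theta v-\theta(1-\theta)v+e^{-b^-}\le\theta v-cb/q_n+\frac12\xi(b)$,
and (a) holds.
\end{proof}

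\subsection{Extraction of the denominators}

\begin{proposition}\label{prop:necessary}
The rotation number $\alpha$ belongs to $\cG(\theta)$.
\end{proposition}

\begin{proof}
Let $P(b)$ be the largest denominator not exceeding $e^{4b/\kappa}$. By
\eqref{eq:nonrigid}, $P(b)\ge cb$. A \emph{step} goes from a denominator $Q$
to a denominator $Q'\ge Q$, and its \emph{cost} is $Q^{-1}\log Q'$.

\textit{1. One application of the recursion.}
For large $b$, choose a valid case of Lemma~\ref{lem:recursion}, and let
$\hat b$ be $b^-$, $b^+$ or $a$ accordingly. We claim that $P(b)$ can be
reached from $P(\hat b)$ in $j\le12$ steps whose total cost $\mathsf c$
satisfies
\begin{equation}\label{eq:telescope}
 \theta^{-j}v(b)+c\,\mathsf c\le v(\hat b)+C\xi(b).
\end{equation}
In case (a), $P(b^-)=q_n$ and a single step costs at most $Cb/q_n$. In case
(b), $P(b^+)\ge q_{n+1}>b^2$ and a single step costs at most $C/b$. Both
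give \eqref{eq:telescope}.

In case (c), go repeatedly from $q_i$ to the largest denominator not
exceeding $\min\{P(b),e^{\Lambda_i}\}$. Each step costs at most
$\mu(a)\le v(a)/c_0$. Since $\Lambda_i\ge\max\{\log q_{i+1},\sqrt{q_i}\}$,
two steps from $Q$ either reach $P(b)$ or pass $f(Q):=\exp\sqrt Q$. Now
$f(ca)\ge a^{10}$, and $f(y^{10})\ge(e^y)^{10}$ for large $y$. Thus
$f^5(ca)\ge b^{10}$ and $f^6(ca)>P(b)$, so twelve steps suffice. As
$3c_0\theta^{-12}=1/2$, we obtain \eqref{eq:telescope}.

\textit{2. Iteration.}
Fix a threshold $b_*$ above which step~1 applies. Starting from a large
$b$ and iterating $b\mapsto\hat b$, we obtain
$b_0<b_*\le b_1<\dots<b_I=b$ with $b_{i-1}=\hat b_i$. We have
$b_{i-2}\le\log b_i$. This is clear unless both transitions are of type (b).
In that case let $n,n'$ be the indices attached to $b_i,b_{i-1}$. Then
$\kappa\log q_{n'+1}=b_{i-2}<b_{i-1}=\kappa\log q_{n+1}$, so
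$q_{n'+1}\le q_n\le b_i^2$, and the inequality follows. Consequently
$\sum_{i\ge1}\theta^{-12i}\xi(b_i)\le C$.

Concatenate the steps into a sequence $P(b_0)=Q_0\le\dots\le Q_M=P(b)$.
Multiply \eqref{eq:telescope} for $b_i$ by $\theta^{-M_{i-1}}$, where
$M_{i-1}\le12(i-1)$ is the number of steps taken to reach $P(b_{i-1})$. The
sum over $i$ telescopes and gives
\[
 \sum_{m<M}\theta^{-m}\frac{\log Q_{m+1}}{Q_m}\le C,
\]
with $C$ independent of $b$. Deleting repeated terms only decreases the left
side. We have $Q_0\le P(b_*)$ and $Q_{m+1}\le e^{CQ_m}$. So each $Q_m$ ranges
over a finite set, and $M\to\infty$ as $b\to\infty$. A diagonal argument now
gives an infinite sequence satisfying \eqref{eq:G}.
\end{proof}

\part{Non-rigidity in every regularity}\label{part:examples}

In this part $r$ and $\alpha$ are as in Theorem~\ref{thm:examples}, and
$\theta=\theta_r$. We work on the cylinder $\T\times(-1,1)$ with the rotation
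$R(x,y)=(x+\alpha,y)$. The map $(x,y)\mapsto\sqrt{1/2-y/4}\,e^{2\pi ix}$
embeds the cylinder in $\D$, multiplies area by a constant, and conjugates
$R$ to $\mathcal R_\alpha$. All conjugacies will be supported in
$\{|y|\le1/2\}$.

\section{Arithmetic scales and towers}

Call a denominator $N$ \emph{good} if there is a finite set $\cC\subset\T$
such that the open arcs of half-length $N^{-6}$ centered at $c+j\alpha$,
where $c\in\cC$ and $0\le j<N$, are pairwise disjoint and have total length
at least $1-3N^{-1/2}$. The arcs with a given $c$ are the \emph{levels} of a
\emph{tower}. Any translate of $\cC$ has the same property.

\begin{lemma}\label{lem:good}
For every large denominator $Q$ there is a good denominator $N\in[Q,Q^2]$.
\end{lemma}

\begin{proof}
Let $q_k\le Q^4<q_{k+1}$. The standard partition of $\T$ consists of two
towers of arcs, with heights $q_k$, $q_{k-1}$ and widths
$\|q_{k-1}\alpha\|_\T<1/q_k$, $\|q_k\alpha\|_\T<Q^{-4}$. If $q_k\le Q^2$, take
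$N=q_k$ and discard the second tower. Otherwise take $N=Q$, cut both towers
into blocks of height $N$, and discard the remaining levels. In both cases
we lose length at most $2/Q$. Cutting what is left into towers of width
$2N^{-6}$ loses at most $2N^{-6}(q_k+q_{k-1})\le4Q^{-2}$ more. The total loss
is at most $3/Q\le3N^{-1/2}$.
\end{proof}

\begin{lemma}\label{lem:scales}
There are good denominators $N_m$, $m\ge-1$, with $N_{m+1}\ge N_m^{20}$, such
that the numbers $d_m=N_m^{-1}\log N_{m+1}$ are bounded if $r=1$ and satisfy
$\sum_m\theta^{-m}d_m<\infty$ if $r>1$.
\end{lemma}

\begin{proof}
Let $(Q_i)$ consist of all large denominators if $r=1$, and satisfy
\eqref{eq:G} with $Q_0$ large if $r>1$. Call a block $[40^j,40^{j+1})$
occupied if it contains some $\log Q_i$. In each maximal run of occupied
blocks select every second block, including the last one if the run is
finite. In each selected block keep the largest term. This gives a
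subsequence $Q_{i_m}$ with $Q_{i_{m+1}}\ge Q_{i_m}^{40}$. The block of
$\log Q_{i_m+1}$ is the next selected block or the one just before it, so
$\log Q_{i_{m+1}}\le40^2\log Q_{i_m+1}$. Choose a good
$N_m\in[Q_{i_m},Q_{i_m}^2]$. Then $N_{m+1}\ge N_m^{20}$ and
$d_m\le3200\,Q_{i_m}^{-1}\log Q_{i_m+1}$. Since $i_m\ge m$, the lemma follows.
\end{proof}

\section{Words in one cell}\label{sec:words}

\subsection{Shears, kicks and letters}
Fix an even smooth function $\zeta:\R\to[0,1]$, equal to $1$ on $[-1,1]$ and
supported in $(-2,2)$. For $K,\sigma>0$ define the shear
\[
 H_{K,\sigma}(x,y)=\bigl(x+Ky\,\zeta(Ky/\sigma),\,y\bigr).
\]
It is linear for $|y|\le\sigma/K$, equals the identity for
$|y|\ge2\sigma/K$, and moves points by at most $2\sigma$.

In this section $r\ge1$ is finite. We are given $0<s<1$ and
$0<\omega\le\eta$, with $\eta$ below a small absolute constant. Put
$t=\omega s$ and $\eps=\omega^{r+4}s^{r-1}$, and let
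\begin{equation}\label{eq:standing}
 K\ge(\eps s)^{-2},\qquad \tau=\eta s/K,\qquad b=s\tau.
\end{equation}
Then $\eta s\ge\eps s\ge K^{-1/2}$, $\tau\ge K^{-3/2}$ and $b\ge K^{-2}$. The
\emph{cell} is $(-s,s)\times(-t,t)$. We write
$H(x,y)=(x+\varphi(y),y)$ for $H_{K,\eta s}$.

Let $\zeta_\eta$ be an even cutoff, equal to $1$ on $[-1+4\eta,1-4\eta]$ and
supported in $[-1+3\eta,1-3\eta]$, whose $j$th derivative is $O_j(\eta^{-j})$.
Put $V(x)=\frac12x^2\zeta_\eta(x/s)$ and $v=V'$. Thus $v$ is odd,
$v(x)=x$ for $|x|\le(1-4\eta)s$, and $|v|\le Cs/\eta$ with $C$ absolute. The
\emph{kick} $L_a$ is the time-$a$ map of the Hamiltonian $V(x)\zeta(4y/t)$,
with the sign chosen so that
\begin{equation}\label{eq:kick}
 L_a(x,y)=(x,y+av(x))\qquad(|y|\le t/8,\ |a|\le2\eps).
\end{equation}
After both coordinates are divided by $s$, the $j$th derivatives of the
vector field are $O_j(\omega^{-j-1})$. For $|a|\le2\eps$ the rescaled kick is
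therefore $O_r(\omega s^{r-1})$-close to the identity in
$C^{\lceil r\rceil}$. Scaling back gives $\|L_a-\id\|_{C^r}=O_r(\omega)$.

\begin{definition}\label{def:letters}
An \emph{$A$-letter} is a smooth area-preserving diffeomorphism $L$,
compactly supported in the cell, with
$\|L^{\pm1}-\id\|_{C^r}\le C_r\eta$. Here $C_r$ is a large constant depending
only on $r$. A \emph{$B$-letter} is a map $H^{-1}L_aH$ with $|a|\le2\eps$. A
\emph{word of length $j$} is a composition of $j$ letters of alternating
types.
\end{definition}

The kicks with $|a|\le2\eps$ are $A$-letters. The $B$-letters are also
supported in the cell, since $|\varphi|\le2\eta s$. The identity is a letter
of both types, so concatenating two words needs at most one extra letter.
The inverse of a word is a word of the same length.

\subsection{An expanding word}
We alternate kicks of opposite signs and slowly increasing strengths. The
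increase prevents points that leave the linear region from coming back.

\begin{lemma}\label{lem:fast}
Let $2\le n\le1/(3s)$ be even. There is a word $Z$ of length $n+1$ with
$Z(0)=0$ and
\[
 \mathsf A:=DZ(0)=\begin{pmatrix}\Gamma&\gamma\\0&\Gamma^{-1}\end{pmatrix},
 \qquad(K\eps)^n\le\Gamma\le K^n,\qquad|\gamma|\le\frac\Gamma{\eps s},
\]
such that every $z=(x,y)$ with $|y|\le\eps sb$ satisfies:
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item $|\pr_1Z(z)|\le b$ if and only if $|\pr_1\mathsf Az|\le b$, and in that
case $Z(z)=\mathsf Az$ and $|x|\le b$;
\item if $|\pr_1Z(z)|>b$, then $|\pr_2Z(z)|\le\omega|\pr_1Z(z)|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\eps_j=(1+j/n)\eps$ and
\[
 Z=L_a\circ(H^{-1}L_{-\eps_n}H)\circ L_{\eps_{n-1}}\circ\cdots\circ
 (H^{-1}L_{-\eps_2}H)\circ L_{\eps_1},
\]
where $a$ is chosen below. Let $(x_j,(-1)^{j-1}p_j)$ be the image of $z$
after the $j$th kick and the shear that follows it, so that
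$(x_0,p_0)=(x,-y)$. As long as \eqref{eq:kick} applies,
\begin{equation}\label{eq:rec}
 p_j=\eps_jv(x_{j-1})-p_{j-1},\qquad x_j=x_{j-1}+\varphi(p_j).
\end{equation}
The \emph{linear recursion} is obtained by replacing $v(x)$ and $\varphi(p)$
with $x$ and $Kp$. Both recursions commute with $z\mapsto-z$.

\textit{1. An invariant cone.}
Consider the condition
\begin{equation}\label{eq:cone}
 x_j>0,\qquad-(\eps/n)x_j\le p_j\le\eps_{j+1}x_j.
\end{equation}
If it holds and $v(x_j)=x_j$, then $0\le p_{j+1}\le\eps_{j+2}x_j$ and
$x_{j+1}\ge x_j$. So it holds at time $j+1$. The same is true for the linear
recursion.

On the linear orbit of $(1,0)$ we thus have $0\le Kp_j\le x_j$, and hence
$K\eps x_j\le x_{j+1}\le Kx_j$. Take $a=p_n/x_n\in[0,1/K]$ on this orbit. Then
$\mathsf A$ is triangular and $\Gamma=x_n$ has the stated bounds. The vectors
$(1,\pm\eps/n)$ satisfy \eqref{eq:cone}, so $\Gamma\pm\gamma\eps/n>0$. This
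bounds $\gamma$.

\textit{2. A barrier.}
In \eqref{eq:rec}, the first coordinate changes only at times $j$ with
$|p_j|\le2\tau$, and then by at most $2\eta s$. Note that $|p_0|\le2\tau$. If
$|p_j|\le2\tau$ and $x_j=\dots=x_{i-1}$, then
\begin{equation}\label{eq:alternating}
 p_i=(\eps_i-\eps_{i-1}+\dots\pm\eps_{j+1})\,v(x_j)\mp p_j,
\end{equation}
and the alternating sum lies in $[\eps/n,2\eps]$. By induction
$|p_i|\le C\eps s/\eta\le t/8$ for all $i$, which justifies \eqref{eq:rec}.

Suppose that $j$ is the first time at which $s/4\le|x_j|\le s/2$. Then
$|p_j|\le2\tau$, and \eqref{eq:alternating} gives inductively
$|p_i|\ge\eps s/(4n)-2\tau>2\tau$ and $x_i=x_j$ for all $i>j$. No step can jump
over this range. So if $|x_0|\ge s/4$, then $|x_n|\ge s/4$ and
$|\pr_2Z(z)|\le C\eps s/\eta\le\omega|x_n|$. If $|x_0|<s/4$, then
$|x_j|\le s/2$ and $v(x_j)=x_j$ for all $j$.

\textit{3. No return.}
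If $|x_i|\le b$ for all $i<j$, then $|p_j|\le\eps sb+2n\eps b\le\tau$. Thus the
two recursions agree up to and including the first time $j$ with $|x_j|>b$.
Suppose that there is such a time, say with $x_j>b$. If $j=0$, then
\eqref{eq:cone} holds because $|p_0|\le\eps sb$. If $j>0$, it holds because
$p_j=(x_j-x_{j-1})/K\in(0,2x_j/K]$. By steps 1 and~2, both recursions end
with $|x_n|>b$. When $|x_0|<s/4$, the cone also gives
$|\pr_2Z(z)|\le4\eps|x_n|$. If there is no such time, the recursions agree
throughout. This proves (i) and (ii).
\end{proof}

\subsection{A contracting word}
Much weaker kicks bring almost the whole width of the cell into the linear
region of $Z$. Put
\[
 \Pi(j)=[-(1-j\eta)s,(1-j\eta)s]\times[-K^{-6},K^{-6}].
\]

\begin{lemma}\label{lem:slow}
There are $\mu\in[\tau/2,\tau]$ and a word $P$ of length at most
$4\eta^{-1}\log K$ such that $P(\Pi(6))\subset\{|x|\le b\}$ and, on $\Pi(6)$,
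the map $P$ is linear and upper triangular with diagonal $(\mu,\mu^{-1})$.
\end{lemma}

\begin{proof}
Let $a=\eta/K$ and $W=L_{-a/(1-\eta)}\circ(H^{-1}L_aH)$. If
$|x|\le(1-5\eta)s$ and $|y|\le\eta\tau$, all intermediate points satisfy
$|x|\le(1-4\eta)s$ and $|y|\le\tau$, because $as=\tau$. On this rectangle,
therefore,
\[
 W(x,y)=\bigl((1-\eta)x-\eta Ky,\ (1-\eta)^{-1}y\bigr).
\]
The off-diagonal entry of the $j$th power of this matrix is at most
$K(1-\eta)^{-j}$ in absolute value. Let $k$ be least with
$\mu:=(1-\eta)^k\le\tau$; then $k\le2\eta^{-1}\log K$. For $|y|\le K^{-6}$ we
have $|y|/\mu\le\eta\tau$ and $K|y|/\mu\le\eta\mu s$. So for $j\le k$ the $j$th
iterate of a point of $\Pi(6)$ stays in the rectangle, with
$|x|\le(1-5\eta)(1-\eta)^js$. Take $P=W^k$.
\end{proof}

\subsection{Renewal of the shear}
The following proposition is the source of the factor $\theta_r$. A word
of about $2n$ letters produces a shear of slope about $K^{(1+1/r)n}$.

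\begin{proposition}\label{prop:renewal}
Let $n$ be even with $8r\le n\le1/(3s)$, and let $0<\sigma\le\eta s/2$. There
are a word $\Theta$ of length at most $2n+9\eta^{-1}\log K$ and a number $K'$
such that $\Theta=H_{K',\sigma}$ on $\Pi(7)$ and
\[
 \eta\,\sigma^{1-1/r}(K\eps)^{(1+1/r)n}\le K'\le K^{2n+4}.
\]
\end{proposition}

\begin{proof}
Take $Z$ and $P$ from the two lemmas, and put
\[
 \Gamma_1=\Gamma/\mu\in[(K\eps)^n,K^{n+2}],\qquad
 \rho=\Bigl(\frac\sigma{\eta\Gamma_1}\Bigr)^{1/r},\qquad
 \psi(y)=\eta\rho^{r-1}y\,\zeta(y/\rho).
\]
Since $K\eps\ge K^{1/2}$, we have $2\rho\le2K^{-4}\le\eps sb$. The odd function
$\psi$ has a primitive $\Psi$ supported in $(-2\rho,2\rho)$. Let $S$ be the
time-one map of the Hamiltonian $\Psi(y)\zeta(4x/s)$, with the sign chosen so
that $S(x,y)=(x+\psi(y),y)$ for $|x|\le b$. After both coordinates are divided
by $\rho$, the vector field is $O_r(\eta\rho^{r-1})$ in $C^{\lceil r\rceil}$.
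Hence $S$ is an $A$-letter. Define
\[
 \Theta=P^{-1}ZSZ^{-1}P,\qquad
 K'=\eta\rho^{r-1}\Gamma_1^2=\eta^{1/r}\sigma^{1-1/r}\Gamma_1^{1+1/r}.
\]
The length of $\Theta$ and the number $K'$ satisfy the stated bounds. Moreover
$H_{K',\sigma}(x,y)=(x+\Gamma_1\psi(\Gamma_1y),y)$.

Let $z=(x,y)\in\Pi(7)$ and $z'=H_{K',\sigma}(z)\in\Pi(6)$. The points
$w=\mathsf A^{-1}P(z)$ and $w'=\mathsf A^{-1}P(z')$ have height $\Gamma_1y$, and
$w'-w=(\psi(\Gamma_1y),0)$. Suppose first that $|\Gamma_1y|<2\rho$. By
Lemma~\ref{lem:fast}(i), $Z(w)=P(z)$, $Z(w')=P(z')$ and $|\pr_1w|\le b$. Hence
$S(w)=w'$ and $\Theta(z)=z'$. Now suppose that $|\Gamma_1y|\ge2\rho$. If
$Z^{-1}P(z)$ had height less than $2\rho$ in absolute value, it would equal
$w$ by the same lemma, which is impossible. So $S$ fixes this point, and
$\Theta(z)=z=z'$.
\end{proof}

\section{The inductive construction}

\subsection{Parameters}
Take $N_m$ and $d_m$ from Lemma~\ref{lem:scales}. If $r$ is finite, put
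$r_m=r$. If $r=\infty$, choose nondecreasing integers $1\le r_m\le m+1$ tending
to infinity so slowly that $\sum C_{r_m}2^{-m}$ and
$\sum\theta^{-m}r_{m+1}d_m$ converge. In all cases $1+1/r_m\ge2\theta$ and
\[
 D:=\sup_{m\ge0}\theta^{-m}d_m+\sum_{m\ge0}\theta^{-m}(r_{m+1}-1)d_m<\infty.
\]
For $r=1$ the sum vanishes, which is why bounded $d_m$ suffice there. Fix
$\lambda_0=50(1+D)$. Deleting initial terms of $(N_m)$ and reindexing does
not increase the expression defining $D$. We may therefore assume that
$N_{-1}$ is as large as we wish in terms of $\lambda_0$ and $r$. For $m\ge0$
put
\begin{gather*}
 \eta_m=N_{m-1}^{-1},\qquad s_m=N_m^{-6},\qquad
 \omega_m=\exp\bigl(-\sqrt{N_{m-1}}\bigr),\\
 t_m=\omega_ms_m,\qquad\eps_m=\omega_m^{r_m+4}s_m^{r_m-1}.
\end{gather*}
In particular we may assume that $\eta_m\le2^{-m}$ and
\begin{equation}\label{eq:large}
 \prod_{m\ge0}(1-12\eta_m)\ge\tfrac12,\qquad
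 \sum_{m\ge0}\theta^{-m}(r_{m+1}+4)N_m^{-1/2}\le\tfrac12.
\end{equation}
Stage $m$ uses the towers of the good denominator $N_m$, with base set
$\cC_m$. Each level carries a copy of the cell
$(-s_m,s_m)\times(-t_m,t_m)$, and we use coordinates centered on it. Let
$o=(0,0)$.

\subsection{The induction}

\begin{proposition}\label{prop:induction}
There are an open set $\mathcal U\ni o$, base sets $\cC_m$, numbers
$K_m=e^{\lambda_mN_m}$ and smooth area-preserving diffeomorphisms $h_m$ such
that, for all $m\ge0$:
\begin{enumerate}[label=\textnormal{(I\arabic*)}]
\item $\frac14\theta^m\lambda_0\le\lambda_m\le\lambda_0$.
\item Every tower of stage $m$ but one has twenty marked levels, of types
$B,A,\dots,B,A$ in this order. On the rectangle
$\{|x|\le(1-7\eta_m)s_m,\ |y|\le t_{m+1}\}$ of a marked level, $h_m$ is the
identity for type $A$, and $H_{K_m,\eta_{m+1}s_{m+1}}$ for type $B$.
\item $h_m(o)=o$. If $|y|\le t_{m+1}$ and $h_m(x,y)\in\mathcal U$, then
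\[
 2\|x\|_\T\le b_{m+1}+|y|/\omega_{m+1},\qquad\text{where }
 b_{m+1}=\eta_{m+1}s_{m+1}^2/K_m.
\]
\item For $m\ge1$, the maps $F_m=h_mRh_m^{-1}$ satisfy
$\|F_mF_{m-1}^{-1}-\id\|_{C^{r_m}}\le2C_{r_m}\eta_m$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $m=0$ take $0\in\cC_0$, and mark twenty levels in every tower except the
one over $0$. On each cell of type $B$, let $h_0$ be the time-one map obtained
by multiplying the compactly supported Hamiltonian of $H_{K_0,\eta_1s_1}$ by
$\zeta_{\eta_0}(x/s_0)$. Let $h_0=\id$ elsewhere, and take
$\mathcal U=B(o,b_1/2)$.

Now let $m\ge1$ and suppose that the earlier stages are constructed. We
apply Section~\ref{sec:words} with the parameters $r_m,\eta_m,s_m,\omega_m$ and
$K=K_{m-1}$. Then $b=b_m$, and $H$ is the shear in (I2) for stage $m-1$.
Condition \eqref{eq:standing} holds by \eqref{eq:large} and (I1):
\begin{equation}\label{eq:admissible}
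 \frac{\log(\eps_ms_m)^{-2}}{N_{m-1}}
 =\frac{2(r_m+4)}{\sqrt{N_{m-1}}}+12r_md_{m-1}
 \le\theta^{m-1}(1+12D)\le\lambda_{m-1}.
\end{equation}
Since $\log K\le\lambda_0N_{m-1}$, we also have
\begin{equation}\label{eq:height}
 t_{m+1}\le\omega_{m+1}\le K^{-6}.
\end{equation}

\textit{1. Slots.}
For $x\in\T$, call a time $j$ a \emph{slot} if $x+j\alpha$ is within
$(1-8\eta_{m-1})s_{m-1}$ of the center of a marked level of stage $m-1$. The
slot inherits the type of that level. On the stage-$m$ cell centered at
$x+j\alpha$, the map $h_{m-1}$ is then the identity for type $A$, and $H$ for
type $B$. Slots come in groups of twenty, one group for each passage through
the central part of a marked tower. So their types alternate.

There are at most $N_{m-1}^5$ marked towers, and their total length is at
least $1-\eta_{m-1}$. By the Denjoy--Koksma inequality, $N_m$ consecutive
points of an orbit visit an arc of length $l$ at least $N_ml-2$ times. Apply
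this to the central parts of the bases. All but the last of the resulting
passages are complete, so any $N_m$ consecutive times contain at least
$20(1-10\eta_{m-1})N_m/N_{m-1}$ slots. Choose an even integer $n$ with
\begin{equation}\label{eq:n}
 (1-12\eta_{m-1})\frac{N_m}{N_{m-1}}\le2n\le
 (1-11\eta_{m-1})\frac{N_m}{N_{m-1}}.
\end{equation}
Then $10r_m\le n\le1/(30s_m)$, and the number of slots exceeds
$20(2n+N_{m-1}^{18})$.

\textit{2. Filling the towers.}
Let $\Theta$ and $K_m:=K'$ be given by Proposition~\ref{prop:renewal}, with this
$n$ and $\sigma=\eta_{m+1}s_{m+1}$. The length of $\Theta$ is at most
$2n+9\lambda_0N_{m-1}^2$. Let $Z_*$ be the word of Lemma~\ref{lem:fast} with $10n$
in place of $n$. To \emph{write} a word in a tower means to assign its
letters, in the order in which they act, to successive slots of the same
types. All unused levels receive the identity.

Let $-j$ be the $20n$th slot before time $0$ on the orbit of $0$; then
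$j<N_m$. Translate $\cC_m$ so that it contains $-j\alpha$. One level of the
corresponding tower is centered at $o$, with at least $20n$ slots on each
side. Write $Z_*$ before this level and $Z_*^{-1}$ after it. In every other
tower write $\Theta,\Theta^{-1},\dots,\Theta,\Theta^{-1}$, twenty words in all.
After each of them leave one slot of type $A$ unused. Mark it, for stage $m$,
with type $B$ after $\Theta$ and with type $A$ after $\Theta^{-1}$. Step~1
provides enough slots.

If $\Delta_i$ is the letter on level $i$ of a tower, let
$M=\Delta_i\circ\dots\circ\Delta_0$ on the cell of that level. Let $M=\id$
outside the cells, and set $h_m=h_{m-1}M$. On the newly marked cells
$h_{m-1}$ is the identity and $M$ is $\Theta$ or the identity. With
\eqref{eq:height}, this proves (I2).

\textit{3. Size of the perturbation.}
On the top level of each tower $M=\id$. Hence $\Delta=MRM^{-1}R^{-1}$ equals
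$\Delta_i$ on level $i$ and is the identity outside the cells. We have
$F_mF_{m-1}^{-1}=h_{m-1}\Delta h_{m-1}^{-1}$. Conjugation by $h_{m-1}$ leaves an
$A$-letter unchanged and turns a $B$-letter $H^{-1}L_aH$ into $L_a$. So
$F_mF_{m-1}^{-1}$ is a product of translates of $A$-letters with disjoint
supports. We take the $C^r$ norm to be the maximum of its defining seminorms.
At most two factors contribute to a H\"older quotient, and (I4) follows.

\textit{4. The new rate.}
By \eqref{eq:n}, $\log K_m\le(2n+4)\log K\le\lambda_{m-1}N_m$. Put
\[
 \delta_i=\frac{\log(1/\eps_{i+1})}{N_i}
 =\frac{r_{i+1}+4}{\sqrt{N_i}}+6(r_{i+1}-1)d_i,
 \qquad\text{so that}\quad\sum_{i\ge0}\theta^{-i}\delta_i\le1+6D.
\]
We have $\eta_m\sigma^{1-1/r_m}\ge e^{-\delta_mN_m}$. The lower bound of
Proposition~\ref{prop:renewal} and \eqref{eq:n} therefore give
\[
 \lambda_m\ge\theta(1-12\eta_{m-1})(\lambda_{m-1}-\delta_{m-1})-\delta_m.
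\]
The same inequality holds at the earlier stages. By \eqref{eq:large},
\[
 \theta^{-m}\lambda_m\ge\lambda_0/2-2(1+6D)\ge\lambda_0/4.
\]
This proves (I1), and hence \eqref{eq:admissible} for the next stage. In
particular $b_{m+1}\ge K_m^{-2}\ge K^{-4n-8}$.

\textit{5. The preimage of $\mathcal U$.}
On the cell centered at $o$ we have $M=Z_*$, so $h_m(o)=o$. Let $z=(x,y)$
satisfy $|y|\le t_{m+1}$ and $h_m(z)\in\mathcal U$, and write $M(z)=(X,Y)$. Then
$|Y|<t_m$, and (I3) for stage $m-1$ gives
\[
 2\|X\|_\T\le b_m+|Y|/\omega_m<2s_m.
\]
So $M(z)$ and $z$ lie in the cell centered at $o$, and $(X,Y)=Z_*(z)$. By
\eqref{eq:height}, Lemma~\ref{lem:fast} applies to $z$. If $|X|>b_m$, part (ii)
gives $|Y|\le\omega_m|X|$, contradicting the last display. Thus $|X|\le b_m$.
The expansion $\Gamma$ of $Z_*$ is at least $K^{5n}$, so part (i) gives
\[
 |x|\le\frac{b_m}\Gamma+\frac{|y|}{\eps_ms_m}
 \le K^{-5n}+K^{1/2}|y|\le\tfrac12\bigl(b_{m+1}+|y|/\omega_{m+1}\bigr).
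\]
This is (I3).
\end{proof}

\section{Convergence and proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:examples}]
\textit{1. Convergence.}
Let $k=r$ if $r$ is finite, and let $k\ge1$ be any integer otherwise. By (I4),
the numbers $a_m=\|F_mF_{m-1}^{-1}-\id\|_{C^k}$ are summable. The chain rule
then bounds $\|DF_m\|_0=\|DF_m^{-1}\|_0$ uniformly. For maps $f$ with uniformly
bounded first derivatives one has
$\|u\circ f\|_{C^k}\le C\|u\|_{C^k}(1+\|f\|_{C^k})$
\cite[Appendix~A]{Hormander}. Hence
\[
 \|F_m-F_{m-1}\|_{C^k}\le Ca_m(1+\|F_{m-1}\|_{C^k}).
\]
So $(F_m)$ is bounded, and then Cauchy, in $C^k$. Its limit $F$ is a
bi-Lipschitz homeomorphism of class $C^r$ with Jacobian one, hence an
area-preserving $C^r$ diffeomorphism. Extend all these maps to $\D$ by
$\mathcal R_\alpha$. This gives (i) and (ii).

\textit{2. Absence of periodic points.}
Lift $F_m$ and $F$ to the cover of $\An$ so that they are the translation by
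$\alpha$ near the outer boundary. These lifts converge uniformly, and all
orbits of $\widetilde F_m$ have rotation number $\alpha$. Suppose that
$\widetilde F^q(z)=\sT^pz$ with $q\ge1$. Choose $p'/q'$, with $q'\ge1$, strictly
between $p/q$ and $\alpha$. Put $g=\sT^{-p'}\widetilde F^{q'}$ and
$g_m=\sT^{-p'}\widetilde F_m^{q'}$. Then $g^q(z)=\sT^lz$, where $l=pq'-p'q$
satisfies $l(q'\alpha-p')<0$. In particular $g(z)\ne z$, so $z$ lies in a small
open disk $U$ whose closure is free for $g$. For large $m$, the disk $U$ is
free for $g_m$ and $g_m^q(U)$ meets $\sT^lU$. This contradicts
Lemma~\ref{lem:sign}. Thus $F$ is a pseudo-rotation.

\textit{3. The non-recurrent point.}
Fix $j\ne0$. We have $F_m^j(o)=h_m(j\alpha,0)$, and by (I3) this point is outside
$\mathcal U$ as soon as $b_{m+1}<\|j\alpha\|_\T$. Since $b_m\to0$ and
$\mathcal U$ is open, $F^j(o)\notin\mathcal U$. This proves (iii).
\end{proof}

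\begin{proof}[Proof of Theorems~\ref{thm:holder} and~\ref{thm:C1}]
We have $\theta_{1+\beta}=(2+\beta)/(2+2\beta)$. If a non-rigid $C^{1,\beta}$
pseudo-rotation has rotation number $\alpha$, then
$\alpha\in\cG(\theta_{1+\beta})$ by Proposition~\ref{prop:necessary}. The converse
is Theorem~\ref{thm:examples} with $r=1+\beta$. For $\beta=1$ that example is
$C^2$, and every $C^2$ map of $\D$ is $C^{1,1}$, so the two classes have the same
criterion. Finally, Theorem~\ref{thm:examples} with $r=1$ gives a non-rigid $C^1$
pseudo-rotation whenever $\cE(\alpha)<\infty$. If $\cE(\alpha)=\infty$, every
Lipschitz pseudo-rotation with rotation number $\alpha$ is rigid by
\cite[Theorem~2]{AFLXZ}.
\end{proof}

\end{document}
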